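\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\XX}{\mathcal X}\newcommand{\GG}{\mathcal G}\newcommand{\NN}{\mathcal N}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\tube}{tube}
\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\SO}{SO}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rational points on genus one fibred surfaces over function fields of large characteristic}
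\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider surfaces over a global function field that are fibred in curves of genus one over $\PP^1$, with reduced fibres and non-constant $j$-invariant. In any bounded family, and in every sufficiently large characteristic, we show that the Brauer--Manin obstruction is the only obstruction to the existence of a rational point. This is unconditional when the surface has only the obvious Tate classes, for example for K3 surfaces of Picard rank two. In general it assumes the finiteness of Tate--Shafarevich groups of elliptic curves. Nothing is assumed about the index of the fibration or the torsion of its Jacobian. The proof combines an integral big monodromy theorem with the rank one case of the Birch and Swinnerton-Dyer conjecture.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Some surfaces}
Let $K$ be a field of characteristic different from $2$ and $3$. A \emph{pencil} over $K$ is a smooth projective geometrically integral surface $X$ with a relatively minimal genus one fibration $\pi\colon X\to\PP^1_K$ that has reduced geometric fibres and non-constant $j$-invariant. So every geometric fibre has type $\mathrm I_n$, II, III or IV, and some fibre has type $\mathrm I_n$ with $n\geq1$. We do not assume that $\pi$ has a section.

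Now let $K$ be a global function field of characteristic $p$. We say that the pencil has \emph{rank zero} if, for some prime $\ell\neq p$, the space $H^2(X_{K^s},\QQ_\ell(1))^{\Gal(K^s/K)}$ is contained in the span of a hyperplane section and the components of the fibres. We write $X(\mathbf A_K)^{\Br}$ for the set of adelic points orthogonal to $\Br X$. It contains $X(K)$.

\subsection{Example: K3 surfaces}
Skorobogatov \cite{Sk} conjectured that $X(K)$ is dense in $X(\mathbf A_K)^{\Br}$ for every K3 surface $X$ over a number field. In particular, $X$ should have a rational point whenever this set is non-empty. The same question can be asked over global function fields, see \cite{Va}. We answer the existence question for the following surfaces.

\begin{theorem}\label{T:K3}
Fix integers $n,d\geq1$. There is a constant $p_0$ with the following property. Let $K=\FF_q(t)$ have characteristic greater than $p_0$. Let $X\subseteq\PP^1_K\times\PP^n_K$ be a K3 surface defined by polynomials over $\FF_q$ of degree at most $d$ in $t$ and in the coordinates. Suppose that $X\to\PP^1_K$ is a genus one fibration with non-constant $j$-invariant, and that $X(\mathbf A_K)^{\Br}\neq\emptyset$.
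\begin{enumerate}
\item[(i)] If $\Pic X$ has rank $2$, then $X(K)$ is infinite.
\item[(ii)] The same holds for any Picard rank, provided that the geometric fibres are reduced and that elliptic curves over $K$ have finite Tate--Shafarevich groups.
\end{enumerate}
\end{theorem}

Part (i) is unconditional. Two is the smallest possible Picard rank of a K3 surface with a genus one fibration.

\subsection{General setup}\label{SS:setup}
Let $T$ be a scheme of finite type over $\ZZ$. Let $\mathcal B\to T$ be a smooth projective family of geometrically connected curves, and fix a projective morphism $\mathcal W\to\mathcal B\times\PP^1$. A point $s\in T(\FF)$, with $\FF$ a finite field, gives a global field $K_s=\FF(\mathcal B_s)$. The generic fibre of $\mathcal W_s\to\mathcal B_s$ is a $K_s$-scheme $X_s$ with a morphism $\pi_s\colon X_s\to\PP^1_{K_s}$.

\subsection{Main result}

\begin{theorem}\label{T:main}
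There is a constant $p_0$, depending only on the data of \S\ref{SS:setup}, with the following property. Take $s\in T(\FF)$, where $\FF$ is a finite field of characteristic $p>p_0$, such that $\pi_s$ is a pencil. Suppose that $X_s$ has an adelic point orthogonal to the prime-to-$p$ torsion of $\Br X_s$. Suppose also that one of the following holds:
\begin{enumerate}
\item[(a)] $\pi_s$ has rank zero;
\item[(b)] the Jacobians of the smooth fibres of $\pi_s$ over $\PP^1(K_s)$ have finite Tate--Shafarevich groups.
\end{enumerate}
Then some smooth fibre of $\pi_s$ has infinitely many $K_s$-points.
\end{theorem}

\begin{remark}
The theorem applies, for instance, to all but finitely many reductions of a pencil over $\QQ(t)$ and to all their constant field extensions. It does not prove the whole function field analogue of Skorobogatov's conjecture. We do not treat weak approximation, non-reduced fibres, constant $j$-invariant, or K3 surfaces without a genus one fibration. The constant $p_0$ is not explicit.
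\end{remark}

\subsection{Example: hypersurfaces in $\PP^1\times\PP^1\times\PP^2$}
In the next example, local solubility and the Brauer--Manin condition are automatic.

\begin{theorem}\label{T:hyp}
Fix $a,b\geq1$. Let $W\subseteq\PP^1\times\PP^1\times\PP^2$ be a smooth hypersurface of tridegree $(a,b,3)$ over a finite field whose characteristic is large in terms of $a$ and $b$. Suppose that each geometric fibre of the first projection $W\to\PP^1$ is smooth or has a single ordinary double point. Suppose also that the second projection makes the generic fibre into a pencil. Then $W\to\PP^1$ has infinitely many sections.
\end{theorem}

The generic fibre is a K3 surface when $b=2$, and has Kodaira dimension one when $b\geq3$.

\subsection{Some related results}
Over number fields, the Hasse principle for K3 surfaces has been approached by Swinnerton-Dyer's method. Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS}, and later Wittenberg \cite{Wi}, treated pencils of $2$-coverings of elliptic curves with rational $2$-torsion. They assume Schinzel's hypothesis, the finiteness of Tate--Shafarevich groups, and an arithmetic condition on the pencil. For Kummer surfaces, see \cite{SSD,HS,Mo}. Colliot-Th\'el\`ene and Skorobogatov \cite{CS} recently obtained the first unconditional cases over $\QQ$, for certain Kummer surfaces and certain pencils from \cite{CSS}. The K3 surfaces in these works have large geometric Picard rank. We know of no earlier result of this kind, over any global field, for K3 surfaces of geometric Picard rank two or for pencils of arbitrary index. In characteristic $2$, Valloni \cite{Va} showed that the weak approximation part of the conjecture can fail.

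For zero-cycles over function fields, Saito \cite{Sa} and Colliot-Th\'el\`ene related the local-global principle to the integral Tate conjecture for one-cycles. See Scavia--Suzuki \cite{SS} and Tian--Xu \cite{TX} for recent progress. Lemma~\ref{L:BM} below is a form of Saito's duality argument. A zero-cycle may be assembled from many fibres of $\pi$. To get a rational point, we must find a divisor of degree one on a single fibre.

The idea of producing cycles from a Frobenius element with a one-dimensional fixed space, by Chebotarev's theorem and the Tate conjecture, is due to Schoen \cite{Sc1,Sc2}. In a family with big orthogonal monodromy, most Frobenius elements have only those eigenvalues $\pm1$ that their determinant forces; see Katz \cite{Ka2} and Zywina \cite{Zy}. We use specialization and equidistribution as in \cite[\S\S3, 6]{Zy}. Our monodromy elements are analogous to the Eichler transformations in Ebeling's work \cite{Eb}, and our use of many bubbles is modelled on the Conway--Parker argument, see \cite{FV}.

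\subsection{Overview}
A $K$-point of $\PP^1$ gives a genus one fibred surface over the constant field. We want a divisor on it of degree one on the fibres. In \S\ref{S:models}, we turn the Brauer--Manin condition into a Frobenius-invariant homology class of degree one on a threefold. In \S\ref{S:sections}, we lift this class to the surfaces, invariantly modulo a lattice $\Lambda$ of vanishing cycles.

The main step is \S\ref{S:big}. There we show that the Frobenius coset contains an element that fixes a lift exactly and has $1$ as a simple eigenvalue on the vanishing cohomology. A simple eigenvalue $1$ of an orthogonal transformation survives perturbation, so Chebotarev's theorem gives actual Frobenius elements with the same properties. This proves Theorem~\ref{T:main} in \S\ref{S:main}. The two examples are deduced in \S\ref{S:examples}.

Besides standard topology, Hodge theory and \'etale cohomology, we use the following results.
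\begin{enumerate}
\item[(R1)] Let $S$ be a smooth projective surface over a finite field with a genus one fibration over a curve, and let $E$ be the Jacobian of the generic fibre. The following are equivalent: $\Br S$ is finite; the Tate--Shafarevich group of $E$ is finite; the rank of $E$ equals its analytic rank \cite{Ta,Mi,Gr}.
\item[(R2)] An elliptic curve of analytic rank one over a global function field has rank one \cite{Qiu}.
\item[(R3)] Let $T$ be a normal integral scheme of finite type over $\ZZ[1/m]$ with generic characteristic $0$, and let $U\to T$ be smooth with geometrically connected fibres. Let $\GG$ be the monodromy group of a lisse $\prod_{\ell\mid m}\ZZ_\ell$-sheaf on $U$, and $\Gamma$ that of its geometric generic fibre. After shrinking $T$, every geometric fibre has monodromy group $\Gamma$ \cite[\S\S8.17--8.18]{Ka1}. For $s\in T(\FF)$, the Frobenius elements of $U_s(\FF)$ then lie, up to conjugacy, in one coset of $\Gamma$. For each open normal subgroup $\GG'$ of $\GG$, they represent every element of this coset modulo $\GG'$ once $|\FF|$ exceeds a bound independent of $s$ \cite[Theorem~9.7.13]{KS}.
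\end{enumerate}

\section{Models}\label{S:models}

\subsection{Construction}\label{SS:model}
Let $k\subseteq\CC$ be a finitely generated field and $B$ a smooth projective geometrically connected curve over $k$. Let $\pi\colon X\to\PP^1_K$ be a pencil over $K=k(B)$, and let $x$ be the coordinate on $\PP^1$. Let $\nu$ be the total number of components of the singular geometric fibres, and $m_0$ the degree of a hyperplane section on a fibre. Put
\[
m=\nu!\,m_0,\qquad \ZZ_m={\prod}_{\ell\mid m}\ZZ_\ell .
\]
A hat on a finitely generated abelian group denotes its tensor product with $\ZZ_m$. Singular homology always refers to complex points.

Extend $\pi$ to a morphism $W\to B\times\PP^1$ with $W$ smooth and projective over $k$. Choose a non-empty finite set $\Sigma\subseteq B$ such that $W$ is a smooth equisingular family of pencils over $B^\circ=B-\Sigma$. The discriminant curve $D\subseteq Y^\circ:=B^\circ\times\PP^1$ is then finite \'etale over $B^\circ$. The components of the singular fibres are parametrized by a finite \'etale cover $\wt D\to D$. The smooth locus $\Theta$ of the singular fibres is a bundle over $\wt D$ with connected fibres. Write $D_j$, $\wt D_a$ and $\Theta_a$ for the geometric components.

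Suppose that for each $v\in\Sigma$ we are given a $k(v)$-point $Q_v$ of $W$ above $v$ at which $W\to B$ is smooth. Lift it to a point $P_v\in X(K_v)$ that lies on a smooth fibre of $\pi$ and has $x(P_v)\neq\infty$. Blow up $Q_v$, discard the strict transform of the fibre over $v$, and repeat this many times along $P_v$. The fibre over $v$ becomes $\Aff^2$. Since $\pi$ is smooth at $P_v$, after enough steps we have
\[
x=x_v+t_v^{N_v}y_v,
\]
where $x_v\in K$, $t_v$ is a uniformizer, and $y_v$ restricts to a non-constant affine linear function on this $\Aff^2$.

Let $Y$ be the union of $Y^\circ$ and the affine lines with coordinates $y_v$. Let $\XX$ be the union of the affine planes and the smooth locus of $W|_{B^\circ}\to Y^\circ$. We obtain a smooth surjective morphism
\[
f\colon\XX\to Y .
\]
After enough blow-ups, $D$ and $B^\circ\times\{\infty\}$ are closed in $Y$. Put $Z=Y^\circ-D$ and $\XX^*=f^{-1}(Z)$. Then $\XX^*\to Z$ is a torus bundle, and we let $V$ be the local system of first homology groups of its fibres. Finally put
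\[
A=H_2(\XX,\ZZ),\qquad\text{so that}\quad \wh A=H^4_c(\XX_{\bar k},\ZZ_m(2)).
\]
The \emph{degree} of a class in $\wh A$ is its degree over $B$.

\subsection{The Brauer--Manin condition}
The construction spreads out over a finitely generated ring. In the next lemma, we keep the same notation for a specialization to a finite field $\FF$ of characteristic prime to $m$.

\begin{lemma}\label{L:BM}
Suppose that $X$ has an adelic point that is orthogonal to the $m$-primary torsion of $\Br X$ and reduces to $Q_v$ for each $v\in\Sigma$. Then Frobenius fixes a class of degree one in $\wh A$.
\end{lemma}
\begin{proof}
Fix $\ell\mid m$, and suppose that the $\ell$-part of $\wh A$ has no such class. By Poincar\'e duality, the map $H^1(\FF,H^2(B_{\bar\FF}))\to H^1(\FF,H^2(\XX_{\bar\FF}))$, with coefficients $\QQ_\ell/\ZZ_\ell(1)$, is not injective. So the element $1/\ell$ of $H^3(B,\QQ_\ell/\ZZ_\ell(1))=\QQ_\ell/\ZZ_\ell$ dies on $\XX$. Consider the Gysin sequence
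\[
H^2(\XX|_{B^\circ},\QQ_\ell/\ZZ_\ell(1))\to\bigoplus_{v\in\Sigma}H^1(\XX_v,\QQ_\ell/\ZZ_\ell)\to H^3(\XX,\QQ_\ell/\ZZ_\ell(1)).
\]
As $\XX_v\cong\Aff^2$, the middle term is $\bigoplus_v\QQ_\ell/\ZZ_\ell$, and the second map factors through the sum. Hence there is an $\ell$-primary class $\beta\in\Br(\XX|_{B^\circ})$ whose residues $r_v$ add up to $1/\ell$.

By purity $\beta\in\Br(W|_{B^\circ})\subseteq\Br X$, so $\beta$ vanishes on $X(K_v)$ for $v\notin\Sigma$. For $v\in\Sigma$, it has invariant $r_v$ at each $\mathcal O_v$-point of $\XX$. These points reduce to $Q_v$ on $W$. The invariant at a local point depends only on its reduction on $W$, because it is the value there of the residue of $\beta$. Our adelic point therefore pairs with $\beta$ to $1/\ell$, which is a contradiction.
\end{proof}

\subsection{Numerical invariants}
We return to $k$. For $\kappa\in\wh A$, let $e(\kappa)$ be its intersection number with the divisor $x=\infty$, and put $n_a(\kappa)=\kappa\cdot\Theta_a$. The Gysin sequence for $Y^\circ\subseteq Y$ shows that $H_2(Y,\ZZ)\cong\ZZ^2$, and that $f_*\kappa$ is determined by $e(\kappa)$ and the degree of $\kappa$.

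\begin{lemma}\label{L:num}
For each $b>0$ there is a finite set $\mathcal E$ of integers greater than $b$ with the following property. If $\sigma\in\Gal(\bar k/k)$ fixes a class of degree one in $\wh A$, then it fixes such a class $\kappa$ for which $e(\kappa)\in\mathcal E$ and all the $n_a(\kappa)$ are integers greater than $b$.
\end{lemma}
\begin{proof}
Let $\NN$ be the affine lattice of integer vectors $(e,(n_a))$ such that, for each $j$, the $n_a$ with $\wt D_a$ above $D_j$ add up to the intersection number of $D_j$ with the degree one class in $H_2(Y,\ZZ)$ of invariant $e$. Let $\NN_0$ be its group of translations. The element $\sigma$ acts on $\NN$ through a permutation of order dividing $m$. The obstruction to a fixed point is therefore killed by $m$, and it vanishes because there is a fixed point over $\ZZ_m$. So $\NN^\sigma$ is non-empty, and it is dense in the set of $\sigma$-fixed $\ZZ_m$-points.

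For $t\in B^\circ$, a hyperplane section of $W_t$ and the curves $\Theta_a\cap W_t$ give classes of degree zero in $A$. They do not depend on $t$ and are permuted by Galois. By Zariski's lemma, their invariants span a subgroup of finite index in $\NN_0$. So their $\sigma$-invariant combinations give a subgroup of finite index in $\NN_0^\sigma$. Adding a $\ZZ_m$-combination of these, we can move the invariants of $\kappa$ into a finite subset of $\NN$ that depends only on the permutation. Now add a large multiple of the hyperplane section.
\end{proof}

\section{Sections and their homology}\label{S:sections}

\subsection{The family of sections}
Fix a large integer $e$. Let $U_e$ be the variety of sections $c\colon B\to Y$ that are transverse to $D$ and for which $c^*x$ has degree $e$. Since $Y$ is open in a ruled surface, $U_e$ is open in a projective bundle over a component of the Picard scheme of $B$. In particular, it is geometrically irreducible. For $c\in U_e(\CC)$, put
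\[
C=c(B),\quad C^*=C\cap Z,\quad S=f^{-1}(C),\quad S^*=f^{-1}(C^*),\quad H=H_2(S,\ZZ).
\]
The groups $H$ form a local system on $U_e(\CC)$ and carry an intersection form. Let $\iota\colon H\to A$ be the natural map.

Over a dense open $U\subseteq U_e$ defined over $k$, the surfaces $S$ are open in a smooth projective family of surfaces $\bar S$ fibred over $B$. Put $\bar H=H_2(\bar S,\ZZ)$. This group is torsion-free, since $\bar S\to B$ has positive Euler number and no multiple fibres, so that $\pi_1(\bar S)=\pi_1(B)$. We write $\bar w$ for the image of $w$ in $\bar H$.

The arithmetic group $\pi_1(U)$ acts on $\wh H=H^2_c(S,\ZZ_m(1))$, on $\wh{\bar H}$, on $\wh A$ and on the components of the fibres. Let $\GG$ be its image under these actions, and let $\Gamma$ be the image of $\pi_1(U_{\bar k})$. The group $\Gamma$ is the closure of the topological monodromy group, and it acts trivially on $\wh A$. Loops in $U_e(\CC)$ can be perturbed into $U(\CC)$, so they give elements of $\Gamma$.

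Let $\gamma$ be a loop in $C^*$ that is null-homotopic in $Z$, and take $v\in V$ at its base point. Trivializing $\XX^*$ over a null-homotopy gives a torus $\gamma\times v$ in $S^*$. Let $\tau(\gamma,v)\in H$ be its class, and let $\Lambda\subseteq H$ be the subgroup generated by all these classes. We have $\iota(\Lambda)=0$.

\subsection{Bubbles}
Let $c_0$ be a section of large degree with function $x_0$. Take $t\in B^\circ$ with $c_0(t)\in Z$ and $x_0(t)\neq\infty$. By Riemann--Roch, there is a function $\psi_t$ with a simple pole at $t$, whose other poles are bounded by those of $x_0$, and which vanishes to order at least $N_v$ at each $v\in\Sigma$. For small $\varepsilon\neq0$, the function $x_0+\varepsilon\psi_t$ defines a section of degree one higher. It is close to $c_0$ outside a small disc around $t$. Inside the disc, it runs once over the fibre $Y_t$ less a small neighbourhood of $c_0(t)$. We call this a \emph{bubble}. The possible $\psi_t$ form a connected set, so a bubble can be moved around a loop.

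Let $\mathfrak M$ be the set of ways to choose one component in each singular fibre of the pencil $W_t$. Put $r=\max(4,|\mathfrak M|)$. As base point of $U$ we take, after a small perturbation, a section
\[
x_0+{\sum}_i\varepsilon_i\psi_{t_i},\qquad i\in\{0\}\sqcup I\sqcup J,\quad |I|=|J|=r.
\]
Here the $t_i$ lie in one small disc that $c_0$ maps into a ball in $Z$. Over that ball we identify $V$ with a fixed symplectic lattice of rank two, also written $V$. Let $\Delta_i$ be the disc of bubble $i$ and $\partial_i$ its boundary. The loop $\partial_i$ is null-homotopic in $Z$.

Bubble $0$ maps onto the fundamental group of the fibre $Z_t$, and the part of $C^*$ outside all the discs maps onto $\pi_1(B^\circ)$. Hence:
\begin{equation}\label{E:onto}
\text{the part of $C^*$ outside the $\Delta_i$, $i\in I\cup J$, maps onto $\pi_1(Z)$.}
\end{equation}
Let $\Lambda_I\subseteq\Lambda$ be generated by the $\tau(\gamma,v)$ for which $\gamma$ avoids the discs $\Delta_i$ with $i\in I$. Define $\Lambda_J$ in the same way.

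\subsection{Vanishing cycles}
Let $D_c\subseteq D$ be a union of small open discs around the points of $C\cap D$, and let $\wt D_c$ be its preimage in $\wt D$. Put $Y^+=Y-(D-D_c)$ and $S^+=f^{-1}(Y^+)$.

\begin{lemma}\label{L:Lambda}
\begin{enumerate}
\item[(i)] $\Lambda$ is the image of $\ker(H_2(S^*)\to H_2(\XX^*))$, so $\wh\Lambda$ is stable under $\GG$. We have $\Lambda=\Lambda_I+\Lambda_J$.
\item[(ii)] $H/\Lambda$ injects into $H_2(S^+)$. Its image consists of the classes whose push-forward to $H_2(Y^+)$ is a multiple of $[C]$.
\item[(iii)] There are exact sequences, compatible with $f_*$,
\[
H_1(\wt D,\wt D_c)\xrightarrow{\tube}H_2(S^+)\to A\to0,\qquad
H_3(Y)\to H_1(D,D_c)\xrightarrow{\tube}H_2(Y^+)\to H_2(Y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The space $Z$ is a bundle of affine curves over an affine curve, so it is aspherical of homotopy dimension two. By \eqref{E:onto}, the homology of the pair $(Z,C^*)$ with any local coefficients is concentrated in degree two. The Serre spectral sequence gives
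\[
H_3(\XX^*,S^*)=H_2(Z,C^*;V),\qquad H_2(\XX^*,S^*)=H_2(Z,C^*;\ZZ).
\]
The first group is generated by discs bounding any set of normal generators of $\ker(\pi_1(C^*)\to\pi_1(Z))$, with coefficients in $V$. By \eqref{E:onto}, we can choose normal generators that each enter at most one $\Delta_i$ with $i\in I\cup J$. This proves (i).

The inclusion $S-S^*\subseteq S^+-\XX^*$ is a homotopy equivalence of closed submanifolds of codimension two, and $S$ is transverse to the larger one. By the Thom isomorphism, $H_*(S^+,S)=H_*(\XX^*,S^*)$. In the same way, $H_*(Y^+,C)=H_*(Z,C^*)$. This gives (ii).

For (iii), the Thom isomorphism gives $H_i(\XX,S^+)=H_{i-2}(\Theta,\Theta|_{D_c})$. The bundle $\Theta\to\wt D$ has connected fibres, and $\wt D_c$ meets every component of $\wt D$. So this group is $0$ for $i=2$ and is $H_1(\wt D,\wt D_c)$ for $i=3$. The same argument applies to $Y$.
\end{proof}

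Let $P\subseteq\bar H_\QQ$ be the orthogonal complement of the hyperplane class from $W$ and the components of the fibres. Then $P=H^1(B,j_*V_\QQ)$, where $j$ is the inclusion of $C^*$. The image $\bar\Lambda$ of $\Lambda$ lies in $P$. Let $N$ be its $\QQ$-span, and put $N_\ell=N\otimes\QQ_\ell$.

\begin{lemma}\label{L:N}
There is an orthogonal decomposition $P=N\oplus M$ in which restriction of classes from $Z$ identifies $M$ with $H^1(Y_t,j_*V_\QQ)^{\pi_1(B^\circ)}$. The group $\Gamma$ acts trivially on $M$, and through a finite group on the orthogonal complement of $N$ in $\bar H_\QQ$.
\end{lemma}
\begin{proof}
The restriction $H^1(Z,V_\QQ)\to H^1(C^*,V_\QQ)$ is injective by \eqref{E:onto}. By the proof of Lemma~\ref{L:Lambda}(i), its image is the annihilator of $\Lambda$. The $j$-invariant is non-constant, so $H^0(Z_t,V_\QQ)=0$ and $H^1(Z,V_\QQ)=H^1(Z_t,V_\QQ)^{\pi_1(B^\circ)}$.

These are morphisms of mixed Hodge structures \cite{Zu,MS}. The lowest weight parts of $H^1(C^*,V_\QQ)$ and $H^1(Z_t,V_\QQ)$ are $P$ and $H^1(Y_t,j_*V_\QQ)$. By strictness, the orthogonal complement $M$ of $N$ in $P$ is as described. It is a sub-Hodge structure of the polarized Hodge structure $P$, so it is non-degenerate. Classes restricted from $Z$ are invariant under $\Gamma$, and the components of the fibres are finite in number.
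\end{proof}

\subsection{Markings}
A \emph{marking} $z$ is a choice of a point $z_d\in\wt D$ above each $d\in C\cap D$. A class $w\in\wh H$ is \emph{marked} by $z$ if it has intersection number $1$ with the chosen components and $0$ with the other components over $C\cap D$. Such a class has degree one. A marking induces an element of $\mathfrak M$ on each bubble. We call it \emph{full} if every element of $\mathfrak M$ occurs on some bubble in $I$ and on some bubble in $J$.

We choose signs so that the intersection numbers of $\tube(\xi)$ with the components over $C\cap D$ are given by $\partial\xi$. A loop in $U_e$ moves the points $d\in C\cap D$ along paths $\alpha_d$ in $D$, which we call its \emph{path system}. Let $h$ be its monodromy, let $w$ be marked by $z$, and let $\wt\alpha_d$ be the lift of $\alpha_d$ that starts at $z_d$. Then
\begin{equation}\label{E:tube}
hw-w=\tube\Big({\sum}_d\wt\alpha_d\Big)\quad\text{in }\wh{H_2(S^+)}.
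\end{equation}
Indeed, transporting $w$ sweeps out a $3$-chain in $\XX$ whose intersection with $\Theta$ projects to $\sum\wt\alpha_d$.

\begin{lemma}\label{L:paths}
\begin{enumerate}
\item[(i)] Let $\alpha$ be a path in $D_j$ joining two distinct points of $C\cap D_j$. Up to homotopy, the system made of $\alpha$, $\alpha^{-1}$ and constant paths comes from a conjugate of a small loop around the locus of sections simply tangent to $D_j$.
\item[(ii)] Every system of paths that permutes $C\cap D$, and whose sum lies in the image of $H_3(Y)\to H_1(D)$, comes from a loop in $U_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $e$ is large, conditions on jets of bounded order at distinct points of $B^\circ$ are independent. So some section has one simple tangency with $D_j$ and is otherwise transverse to $D$. A small loop around it gives (i) for one path $\alpha$.

The variety of triples $(c,d,d')$ with $d\neq d'$ in $C\cap D_j$ is open in a projective bundle over an open subset of the product of $D_j\times D_j$ with a component of the Picard scheme. Hence it is connected, and its fundamental group maps onto $\pi_1(D_j\times D_j)$. So loops in $U_e$ move any two points of $C\cap D_j$ to any other two along any prescribed paths. Conjugating by such loops gives (i).

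Path systems on $D_j$ form a wreath product $\pi_1(D_j)\wr\mathfrak S_n$, where $n=|C\cap D_j|\geq3$. The systems in (i) generate the kernel of the sum map from this group to $H_1(D_j)$. The group $H_3(Y)$ is generated by the classes $\lambda\times\PP^1$ with $\lambda$ a loop in $B^\circ$. Such a class maps to the full preimage of $\lambda$ in $D$. This is the sum of the path system obtained by moving a bubble around $\lambda$, which proves (ii).
\end{proof}

\begin{proposition}\label{P:lift}
Let $\kappa\in\wh A$ have degree one and $e(\kappa)=e$. Suppose that the $n_a(\kappa)$ are integers greater than $2r\nu$.
\begin{enumerate}
\item[(i)] There is a fully marked $w\in\wh H$ with $\iota(w)=\kappa$.
\item[(ii)] If $w'$ is marked and $\iota(w')=\kappa$, then $hw'-w\in\wh\Lambda$ for some $h\in\Gamma$.
\item[(iii)] Some $\rho\in\Gamma$ acts on $N$ as a reflection and satisfies $\rho w-w\in\wh\Lambda$.
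\end{enumerate}
\end{proposition}
\begin{proof}
We use Lemma~\ref{L:Lambda} throughout. Note that the cokernel of $H_1(\wt D)\to H_1(D)$ is killed by $m$.

(i) We have $f_*\kappa=[C]$, so there is a full marking $z$ with $n_a(\kappa)$ points on $\wt D_a$. Lift $\kappa$ to a class $w^+$ on $S^+$. After adding a tube, we may assume that $w^+$ has the intersection numbers prescribed by $z$. Then $[C]-f_*w^+$ is the tube over a class $\bar\xi\in\wh{H_1(D)}$.

Write $\bar\xi$ as the image of a class in $\wh{H_1(\wt D)}$ plus one integral loop on each $D_j$. Base these loops at points of bubble $0$, and lift them to paths starting at $z$. Adding the corresponding tubes to $w^+$ changes the marking only on bubble $0$, and makes $f_*w^+=[C]$. So $w^+$ now comes from $\wh H$.

(ii) Let $z$ and $z'$ be the markings of $w$ and $w'$. On $S^+$ we have $w-w'=\tube(\xi)$ with $\partial\xi=z-z'$. Since $f_*w=f_*w'$, the projection $\bar\xi$ of $\xi$ to $D$ lies in the image of $\wh{H_3(Y)}$. The obstruction to satisfying these two conditions with an integral $\xi$ lies in a quotient of the above cokernel, and it vanishes over $\ZZ_m$. So integral solutions exist, and they are dense.

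Every component of $\wt D$ contains marked points. Hence an integral solution is a sum of paths that match the points of $z'$ with those of $z$. By Lemma~\ref{L:paths}(ii), their projection is the path system of a loop. Now apply \eqref{E:tube} and the compactness of $\Gamma$.

(iii) Choose a component $D_j$ over which the fibres have type $\mathrm I_n$. As $z$ is full, two of its points lie on the same component of $\wt D$ above $D_j$. Join them by a path, let $\alpha$ be its projection, and let $\rho$ be the monodromy of the loop in Lemma~\ref{L:paths}(i). The two lifts in \eqref{E:tube} cancel, so $\rho w-w\in\wh\Lambda$.

At the tangency, the surface acquires $n$ nodes. So $\rho$ is the product of the reflections in $n$ disjoint vanishing spheres. With suitable orientations, their differences are combinations of fibre components and their sum lies in $P$. Hence $\rho$ acts on $P$ as the reflection in this sum. It acts trivially on $M$, so it is a reflection on $N$.
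\end{proof}

\section{Big monodromy}\label{S:big}

Let $\Gamma_1$ be the group of $h\in\Gamma$ such that $h\bar w-\bar w\in\wh{\bar\Lambda}$ for all $w\in\wh H$, and $\det(h|N_\ell)=1$ for all $\ell\mid m$. It is open in $\Gamma$ by Lemma~\ref{L:N}, since $\bar\Lambda$ has finite index in $N\cap\bar H$. This section is devoted to the following proposition.

\begin{proposition}\label{P:fixed}
Let $w_0\in\wh H$ be fully marked. Let $g\in\GG$ satisfy $gw_0-w_0\in\wh\Lambda$, and $\det(-g|N_\ell)=-1$ for all $\ell\mid m$. Then there are $\lambda\in\wh\Lambda$ and $h\in\Gamma_1$ such that $hg$ fixes $\bar w_0+\bar\lambda$, and $1$ is a simple root of the characteristic polynomial of $hg$ on each $N_\ell$.
\end{proposition}

\subsection{Moving a bubble}
For $i\in I\cup J$, define $\phi_i\colon H\to V$ by $\langle\phi_i(w),y\rangle=w\cdot\tau(\partial_i,y)$. The part $S_{\partial_i}$ of $S$ above $\partial_i$ is the product of $\partial_i$ and a torus. Up to sign, $\phi_i(w)$ is the $V$-component of the $1$-cycle $w\cap S_{\partial_i}$.

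\begin{lemma}\label{L:push}
Let $\gamma$ be a loop in $C^*-\Delta_i$, based near $\Delta_i$, that is null-homotopic in $Z$. There are $h\in\Gamma_1$ and a linear map $y\colon H\to V$ such that
\begin{equation}\label{E:push}
hw=w+\tau(\gamma,\phi_i(w))+\tau(\partial_i,y(w)).
\end{equation}
The group $\Gamma_1$ also contains an element acting by $w\mapsto w+\tau(\partial_i,\phi_i(w))$.
\end{lemma}
\begin{proof}
Let $c'$ be the section with bubble $i$ removed, let $S'$ be its surface, and let $E_t$ be the fibre of $S'$ over $t$. Make $\varepsilon_i$ very small and move $t=t_i$ around $\gamma$. Let $h$ be the monodromy. By excision,
\[
H_2(S,S_{\partial_i})=H_2(S',E_t)\oplus H_2(\XX_t,E_t),
\]
where the summands come from the outside and the inside of $\Delta_i$. The second summand is the stalk at $c'(t)$ of a local system on $Z$, so $h$ acts trivially on it. In the first summand, transporting a relative cycle adds the surface swept out by its boundary. After reversing the direction of travel if necessary, this surface is $\tau(\gamma,\phi_i(w))$.

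Thus $hw-w-\tau(\gamma,\phi_i(w))$ comes from $H_2(S_{\partial_i})$. That group is generated by the tori $\tau(\partial_i,y)$ and the class of a fibre. The fibre does not occur, because it has infinite order in $A$ while the other terms map to zero. This proves \eqref{E:push}.

The map $\phi_i$ kills both tori in \eqref{E:push}. Also $h$ fixes the classes $\tau(\partial_i,y)$, since $V$ has trivial monodromy along $\gamma$. So $h$ is unipotent and lies in $\Gamma_1$.

Finally, rotate $\varepsilon_i$ once around $0$. Near $c'(t_i)$, the section degenerates to a node inside a ball over which $\XX$ is a product. The monodromy is the Dehn twist about $\partial_i$ times the identity of the torus. It acts by $w\mapsto w\pm\tau(\partial_i,\phi_i(w))$.
\end{proof}

Call $w\in\wh H$ \emph{$I$-generating} if the $\phi_i(w)$ with $i\in I$ generate $\wh V$. Define \emph{$J$-generating} in the same way.

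\begin{lemma}\label{L:trans}
Let $w$ be $I$-generating and $w'$ be $J$-generating. If $w'-w\in\wh\Lambda$ and $w^2=w'^2$, then $hw=w'$ for some $h\in\Gamma_1$.
\end{lemma}
\begin{proof}
Write $w'-w=\lambda_I+\lambda_J$ with $\lambda_I\in\wh\Lambda_I$ and $\lambda_J\in\wh\Lambda_J$. Let $R$ be the $\ZZ_m$-span of the $\tau(\partial_i,y)$ with $i\in I\cup J$. The maps $\phi_i$ with $i\in I$ vanish on $\Lambda_I$, and all the $\phi_i$ vanish on $R$.

Apply \eqref{E:push} with $i\in I$ and with loops that avoid the discs indexed by $I$. The effects of these elements on $w$ add up modulo $R$. Since $w$ is $I$-generating and $\Gamma_1$ is compact, we can move $w$ to some $w_1\in w+\lambda_I+R$. In the same way, we can move $w'$ to some $w_2\in w'-\lambda_J+R$. Hence
\[
w_2=w_1+{\sum}_{i\in I\cup J}\tau(\partial_i,y_i).
\]
The vectors $v_i=\phi_i(w_1)$ generate $\wh V$. The equality $w_1^2=w_2^2$ gives $\sum_i\langle v_i,y_i\rangle=0$.

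It follows that $y_i=\sum_ja_{ij}v_j$ for a \emph{symmetric} matrix $(a_{ij})$ over $\ZZ_m$. To see this, change basis in $\ZZ_m^{I\cup J}$ so that $v_1,v_2$ is a basis of $\wh V$ and the other $v_j$ vanish. The relation then says exactly that $a_{12}=a_{21}$.

It remains to show that, for every symmetric matrix, $\Gamma_1$ contains an element acting by
\[
w\mapsto w+{\sum}_{i,j}a_{ij}\,\tau(\partial_i,\phi_j(w)).
\]
These maps compose additively, and Lemma~\ref{L:push} gives the diagonal matrices. For $i\neq j$, apply \eqref{E:push} with $\gamma=\partial_j$. Since $(hw)^2=w^2$, we get $\langle\phi_i(w),y(w)-\phi_j(w)\rangle=0$ for all $w$. The map $\phi_i$ has rank two, as the next proof shows, so $y-\phi_j$ is a scalar multiple of $\phi_i$. Removing this multiple with a diagonal matrix leaves the matrix with $a_{ij}=a_{ji}=1$ and all other entries zero.
\end{proof}

\begin{lemma}\label{L:prob}
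Let $w_0$ be fully marked. For Haar measure on $w_0+\wh\Lambda$, the probability of being $I$-generating exceeds $2/3$. The same holds for $J$. Moreover, $\dim N\geq8$.
\end{lemma}
\begin{proof}
Let $V'$ be the span of the $(a-1)V$ with $a\in\pi_1(Z_t)$. It has finite index in $V$. Represent $a$ by a loop in bubble $i$. By \eqref{E:onto}, we can close it up, outside the discs indexed by $I\cup J$, to a loop $\gamma$ that is null-homotopic in $Z$. Then $\phi_i(\tau(\gamma,v))=\pm(a-1)v$, and the other $\phi_j$ vanish on $\tau(\gamma,v)$. Hence $(\phi_i)_{i\in I}$ maps $\Lambda$ onto a group containing $(V')^I$. In particular, $\dim N\geq2r\geq8$.

The quotient $V/V'$ is the kernel of $H_1(\XX_t^*)\to H_1(Z_t)$. The surface $W_t$ is simply connected, so $H_1(\XX^*_t)$ is generated by the meridians of the components of the singular fibres. A combination of meridians lies in $V/V'$ exactly when its coefficients have the same sum in every singular fibre. So $V/V'$ is generated by the sums of meridians attached to the elements of $\mathfrak M$.

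The part of a marked class $w$ above $\Delta_i$ shows that, up to sign, $\phi_i(w)$ is congruent modulo $\wh{V'}$ to the sum attached to the marking of bubble $i$. So for every $w\in w_0+\wh\Lambda$, the $\phi_i(w)$ with $i\in I$ generate $\wh V/\wh{V'}$.

Now take $\ell\mid m$ and a line in $V/\ell V$. If it contains the image of $V'$, then it never contains all the $\phi_i(w)$ with $i\in I$. Otherwise it contains them all with probability at most $\ell^{-r}$. Finally, $\sum_\ell(\ell+1)\ell^{-4}<1/3$.
\end{proof}

\begin{lemma}\label{L:open}
If a fully marked class exists, then the image of $\Gamma$ in $\prod_{\ell\mid m}\Or(N_\ell)$ is open.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:prob}, there is a class $w$ that is both $I$-generating and $J$-generating, and whose projection $w_N$ to $N_\ell$ is not isotropic. By Lemma~\ref{L:trans}, the $\Gamma$-orbit of $w_N$ contains a neighbourhood of $w_N$ in the quadric of vectors of the same square.

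Let $\mathfrak g\subseteq\mathfrak{so}(N_\ell)=\wedge^2N_\ell$ be the Lie algebra of the Zariski closure of $\Gamma$. It acts semisimply \cite[\S4.2]{De1}. By the proof of Proposition~\ref{P:lift}(iii), it is normalized by the reflection in some vector $\delta$. Put $N'=\QQ_\ell\delta\oplus\mathfrak g\delta$.

Split each $\theta\in\mathfrak g$ into its even and odd parts under the reflection. The odd part is proportional to $\delta\wedge\theta\delta$, and the even part kills $\delta$. Taking brackets of odd parts gives $\mathfrak g\supseteq\wedge^2N'$. The odd parts preserve $N'$. So does an even element $\theta$, because $\theta\theta'\delta=[\theta,\theta']\delta$. Thus $N'$ is $\mathfrak g$-stable.

If $N'_0$ is the radical of $N'$, then $N'_0\wedge N'$ is an ideal of $\mathfrak g$ consisting of nilpotent endomorphisms. By semisimplicity, $N'_0=0$. The square of the projection to $N'$ is then invariant under the identity component of the Zariski closure. That group has a dense orbit on the quadric, so $N'=N_\ell$ and $\mathfrak g=\mathfrak{so}(N_\ell)$.

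The $\ell$-adic Lie algebra of the image of $\Gamma$ is a non-zero ideal of this simple Lie algebra. So the image is open in $\Or(N_\ell)$. Finally, an open subgroup of the image in the product lies in a product of pro-$\ell$ groups for distinct primes, so it is the product of its projections.
\end{proof}

\subsection{Proof of Proposition~\ref{P:fixed}}
The element $g$ preserves $w_0+\wh\Lambda$ and its Haar measure. By Lemma~\ref{L:prob}, we can choose $w=w_0+\lambda$ so that $gw$ is $I$-generating, $w$ is $J$-generating, and the projection $w_N$ to each $N_\ell$ is not isotropic. We have $(gw)^2=w^2$. So Lemma~\ref{L:trans} gives $h_1\in\Gamma_1$ with $h_1gw=w$.

The element $h_1g$ fixes $w_N$, and $\det(-h_1g|N_\ell)=-1$. Hence $-h_1g$ has determinant $1$ on the orthogonal complement $w_N^\perp\subseteq N_\ell$. In other words, $h_1g$ lies in the component of $\Or(w_N^\perp)$ that contains $-1$. The elements without eigenvalue $1$ therefore form a dense Zariski open subset of this component.

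By Lemmas~\ref{L:N} and~\ref{L:open}, the stabilizer of $\bar w$ in $\Gamma_1$ maps onto an open subgroup of $\prod_\ell\SO(w_N^\perp)$. So it contains an element $h_2$ such that $h_2h_1g$ has no eigenvalue $1$ on any of the spaces $w_N^\perp$. Take $h=h_2h_1$. \qed

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

We need one more observation about orthogonal transformations.

\begin{lemma}\label{L:perturb}
Let $L$ be a lattice in a non-degenerate quadratic space over $\QQ_\ell$. Suppose that $1$ is a simple root of the characteristic polynomial of $g\in\Or(L)$. There is an integer $b$ such that every $g'\in\Or(L)$ close enough to $g$ has the same property, and $(g'-1)L$ contains every vector of $\ell^bL$ orthogonal to the fixed line of $g'$.
\end{lemma}
\begin{proof}
Exactly one eigenvalue of $g'$ is close to $1$. The eigenvalues are stable under inversion, so this one equals $1$. Over $\QQ_\ell$, the image of $g'-1$ is the orthogonal complement of the fixed line. The non-zero elementary divisors of $g'-1$ agree with those of $g-1$ when $g'$ is close to $g$, and this gives $b$.
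\end{proof}

Suppose that the theorem is false. Then there are counterexamples $s_n\in T(\FF_n)$ with characteristics tending to infinity. We pass to subsequences freely.

\subsection{A common model}
Replace $T$ by a minimal closed subset that contains $s_n$ for infinitely many $n$. Then $T$ is integral, its function field $k$ has characteristic $0$, and each dense open subset contains almost all the $s_n$. So we may shrink $T$ at will. Being a pencil is a constructible condition, so the generic member is a pencil over $k(B)$. Choose $W$ and $\Sigma$ as in \S\ref{SS:model} and spread them out over $T$.

The threefold $W_{s_n}$ is regular. Hence the given adelic point of $X_{s_n}$ reduces, at each place in $\Sigma$, to a point where $W\to B$ is smooth. These reductions lift $s_n$ to the Weil restriction, from $\Sigma$ to $T$, of the smooth locus of $W\to B$ above $\Sigma$. Replace $T$ by this scheme of finite type and repeat the first reduction. We now have points $Q_v$ over $k$ that specialize to the reductions of our adelic points.

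Construct $f\colon\XX\to Y$ and spread it out. Shrink $T$ so that it is normal, $m$ is invertible, and $\wh A$ is a lisse sheaf compatible with base change. By Lemmas~\ref{L:BM} and~\ref{L:num}, Frobenius at $s_n$ fixes a class $\kappa_n$ to which Proposition~\ref{P:lift} applies. We may assume that $e(\kappa_n)=e$ is independent of $n$, and large enough for \S\S\ref{S:sections}--\ref{S:big}.

Spread out $U$, $S$ and $\bar S$. After shrinking $U$ and $T$, all our local systems are lisse sheaves compatible with base change, and the geometric components of the fibres of $\bar S\to B$ specialize bijectively. We may also assume that (R3) holds for $U$, and for the sheaf on $B^\circ$ with stalks $H^1(Y_t,j_*V)$.

\subsection{The Frobenius cosets}
For large $n$, the set $U_{s_n}(\FF_n)$ is non-empty. Let $g_n\in\GG$ be the Frobenius element of one of its points. We may assume that $g_n$ fixes $\kappa_n$.

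The characteristic polynomial of $g_n$ on $P\otimes\QQ_\ell$ is the normalized $L$-function of an elliptic curve, so it does not depend on $\ell$. The same holds on $M\otimes\QQ_\ell$. Indeed, by Lemma~\ref{L:N}, $M$ is the space of geometric invariants of a self-dual compatible system of pure sheaves on $B^\circ$. By the theory of weights \cite{De2}, the eigenvalues on it can be read off from the poles of the $L$-function of that system. The determinant on $N_\ell$ of an element of $\Gamma$ is also independent of $\ell$. Hence so is that of every element of $\Gamma g_n$.

By Proposition~\ref{P:lift}(i), choose a fully marked $w_n$ with $\iota(w_n)=\kappa_n$. Then $g_nw_n$ is marked and has the same image. By parts (ii) and (iii) of that proposition, we can replace $g_n$ by an element of $\Gamma g_n$ so that
\[
g_nw_n-w_n\in\wh\Lambda,\qquad\det(-g_n|N_\ell)=-1\quad\text{for all }\ell\mid m.
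\]
By compactness, we may assume that $(g_n,w_n)$ converges to a pair $(g,w_0)$. This pair satisfies the hypotheses of Proposition~\ref{P:fixed}. Let $\lambda$ and $h$ be as in its conclusion.

Fix a small open normal subgroup $\GG'$ of $\GG$ with $\Gamma\cap\GG'\subseteq\Gamma_1$. By (R3), for large $n$ there is a point $c_n\in U_{s_n}(\FF_n)$ whose Frobenius class contains an element
\[
g_n'\in(\Gamma\cap\GG')\,hg_n .
\]
The vector $y_n=(g_n'-1)(\bar w_n+\bar\lambda)$ lies in $\wh{\bar\Lambda}$, because $g_n'\in\Gamma_1g_n$. It is orthogonal to every vector fixed by $g'_n$. If $\GG'$ is small and $n$ is large, then $g_n'$ is as close as we like to $hg$, and $y_n$ is as close as we like to $0$.

Apply Lemma~\ref{L:perturb} to $hg$ on $\bar\Lambda\otimes\ZZ_\ell$ for each $\ell\mid m$. It shows that $1$ is a simple eigenvalue of $g_n'$ on each $N_\ell$. It also shows that $y_n=(g_n'-1)\mu_n$ for some $\mu_n\in\wh{\bar\Lambda}$. So $g_n'$ fixes $\bar w_n+\bar\lambda-\mu_n$, which has degree one on the fibres.

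\subsection{The rational point}
Fix such an $n$. Let $\bar S$ now denote the surface over $\FF_n$ attached to $c_n$. Its generic fibre $X_c$ is a smooth fibre of $\pi_{s_n}$. Let $E$ be the Jacobian of $X_c$. The analytic rank of $E$ is the multiplicity of the eigenvalue $1$ of $g'_n$ on $P\otimes\QQ_\ell$, so it is positive.

In case (a), Frobenius has no eigenvalue $1$ on $M\otimes\QQ_\ell$. For a fixed vector would give a Galois-invariant class on $X_{s_n}$ orthogonal to the hyperplane section and to all fibre components. So $E$ has analytic rank exactly one, and (R2) applies. By (R1), in both cases (a) and (b) the group $\Br\bar S$ is finite and $E$ has positive rank.

The Kummer and Hochschild--Serre sequences now show that
\[
\Pic(\bar S)\otimes\ZZ_\ell\to H^2(\bar S_{\bar\FF_n},\ZZ_\ell(1))^{\mathrm{Frob}}
\]
is surjective. So for each $\ell\mid m$, the curve $X_c$ has a divisor of degree prime to $\ell$. It also has a divisor of degree $m_0$, and $m_0$ divides $m$. Hence $X_c$ has a divisor of degree one. By Riemann--Roch it has a rational point, so $X_c\cong E$ has infinitely many. This contradicts the choice of $s_n$. \qed

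\section{Proof of Theorems~\ref{T:K3} and~\ref{T:hyp}}\label{S:examples}

In both theorems, the coefficients of the equations are parametrized by a scheme of finite type over $\ZZ$. So we are in the setting of \S\ref{SS:setup}.

\subsection{Proof of Theorem~\ref{T:K3}}
Part (ii) is case (b) of Theorem~\ref{T:main}. Suppose that $\Pic X$ has rank $2$. Then every closed fibre is irreducible, so the components of a geometric fibre are conjugate and have the same multiplicity. A K3 surface has no multiple fibres, so the fibres are reduced and $X$ is a pencil. The Tate conjecture holds for K3 surfaces over finitely generated fields of odd characteristic \cite{MP}. Hence the pencil has rank zero, and case (a) applies. \qed

\subsection{Proof of Theorem~\ref{T:hyp}}
Let $\FF$ be the finite field, put $K=\FF(t)$, and let $X$ be the generic fibre. Take a prime $\ell$ different from the characteristic. By the weak Lefschetz theorem, $H^2(W_{\bar\FF},\ZZ_\ell(1))$ is freely generated by the three hyperplane classes. By the global invariant cycle theorem \cite{De2}, every Galois-invariant class in $H^2(X_{K^s},\QQ_\ell(1))$ comes from $W_{\bar\FF}$. So the pencil has rank zero.

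The closed fibres $W_v$ are connected and geometrically normal, hence geometrically integral. By the Lang--Weil estimates they have smooth rational points, so $X$ has adelic points. We claim that all of these are orthogonal to any $\ell$-primary class $\beta\in\Br X$.

The smooth locus of a geometric fibre has $H^1(\,\cdot\,,\ZZ/\ell)=0$. Indeed, this holds for the fibre and for its minimal resolution by weak Lefschetz, and the exceptional curve is not divisible by $\ell$ because its square is $-2$. So the residue of $\beta$ along $W_v$ is a constant $r_v\in\QQ_\ell/\ZZ_\ell$. It equals $\inv_v\beta(P_v)$ for every $P_v\in X(K_v)$.

By the Gysin sequence on the complement of the nodes, the class $\sum_vr_v\in H^3(\PP^1,\QQ_\ell/\ZZ_\ell(1))$ dies in $H^3(W,\QQ_\ell/\ZZ_\ell(1))$. This pull-back map is injective, by weak Lefschetz again. Hence $\sum_vr_v=0$, which proves the claim. Now apply case (a) of Theorem~\ref{T:main}. \qed

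\begin{thebibliography}{CSS}
\bibitem[CS]{CS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.
\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. 134 (1998).
\bibitem[De1]{De1} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[De2]{De2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Eb]{Eb} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).
\bibitem[FV]{FV} M. Fried and H. V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. 290 (1991).
\bibitem[Gr]{Gr} A. Grothendieck, \emph{Le groupe de Brauer III}, in Dix expos\'es sur la cohomologie des sch\'emas, 1968.
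\bibitem[HS]{HS} Y. Harpaz and A. N. Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory 10 (2016).
\bibitem[Ka1]{Ka1} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
\bibitem[Ka2]{Ka2} N. M. Katz, \emph{Report on the irreducibility of $L$-functions}, in Number theory, analysis and geometry, Springer, 2012.
\bibitem[KS]{KS} N. M. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS, 1999.
\bibitem[MP]{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[Mi]{Mi} J. S. Milne, \emph{On a conjecture of Artin and Tate}, Ann. of Math. 102 (1975).
\bibitem[Mo]{Mo} A. Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.
\bibitem[Qiu]{Qiu} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. 384 (2022); arXiv:1903.02092.
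\bibitem[MS]{MS} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sa]{Sa} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989).
\bibitem[SS]{SS} F. Scavia and F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem[Sc1]{Sc1} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).
\bibitem[Sc2]{Sc2} C. Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999).
\bibitem[Sk]{Sk} A. N. Skorobogatov, \emph{Diagonal quartic surfaces}, Oberwolfach Rep. 6 (2009).
\bibitem[SSD]{SSD} A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{$2$-descent on elliptic curves and rational points on certain Kummer surfaces}, Adv. Math. 198 (2005).
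\bibitem[Ta]{Ta} J. Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'em. Bourbaki 306 (1966).
\bibitem[TX]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\bibitem[Va]{Va} D. Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, arXiv:2611.33908.
\bibitem[Wi]{Wi} O. Wittenberg, \emph{Intersections de deux quadriques et pinceaux de courbes de genre $1$}, Lecture Notes in Math. 1901, 2007.
\bibitem[Zu]{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients}, Ann. of Math. 109 (1979).
\bibitem[Zy]{Zy} D. Zywina, \emph{Galois groups arising from families with big orthogonal monodromy}, arXiv preprint, 2020.
\end{thebibliography}
\end{document}
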